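\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\newcommand{\bE}{\mathbf{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Deterministic rounding for polynomials, and the Lov\'asz Local Lemma without exponential slack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma shows that a $k$-SAT formula is satisfiable if each variable occurs in at most about $2^k/k$ clauses, and the randomized algorithm of Moser \& Tardos (2010) finds a solution. Deterministic algorithms have needed exponential slack: the best one, due to Chandrasekaran, Goyal \& Haeupler (2013), allows $2^{(1-\delta)k}$ occurrences and takes $m^{O(1/\delta)}$ time on $m$ clauses.

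We give a deterministic algorithm which allows $\Omega(2^k/k^2)$ occurrences and runs in polynomial time, with an exponent that does not depend on $k$. It is a special case of a rounding theorem for polynomials with non-negative coefficients. Under a local condition on expected first derivatives, we find a point at which each polynomial exceeds its mean by only a little. The algorithm descends an explicit barrier function, and a trace inequality shows that this function has no local minimum.

We also treat the criterion $epd \leq 1-\epsilon$ for any fixed $\epsilon>0$. Here we get deterministic polynomial time when the bad events have bounded arity (with unrestricted degree and domain size), and when the degree and arity are at most $2^{O(\sqrt{\log N})}$ for input size $N$.
\end{abstract}

\section{Introduction}
Let $X_1,\dots,X_n$ be independent random variables, and consider $m$ bad events, each determined by at most $k$ of the variables. Suppose that each bad event has probability at most $p$ and shares a variable with at most $d$ bad events, itself included. The Lov\'asz Local Lemma (LLL) \cite{el} states that if $epd \leq 1$, then some assignment avoids all of them.

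The standard test case is $k$-SAT, where each clause has $k$ distinct variables. Gebauer, Szab\'o \& Tardos \cite{gst} showed that the largest number of occurrences per variable which guarantees satisfiability is $(2/e+o(1))2^k/k$. With one more occurrence the problem is NP-complete \cite{kst}.

The first algorithm for the LLL was given by Beck \cite{beck}, and it was improved by Alon \cite{alon} and Srinivasan \cite{srin}, among others. For $k$-SAT, these algorithms need $d \leq 2^{ak}$ for a constant $a<1$. Moser \cite{moser} and Moser \& Tardos \cite{mt} removed this loss with a randomized resampling algorithm, which matches the existential criterion.

\textbf{Deterministic algorithms.} No comparable deterministic algorithm is known. Moser \& Tardos derandomized their algorithm for constant $d$, with a running-time exponent that grows with $d$. Chandrasekaran, Goyal \& Haeupler \cite{cgh} allowed unbounded $d$, at the price of a criterion of the form $epd^{1+\delta} \leq 1$ and an exponent of order $1/\delta$. Harris \cite{harris-lll} extended this to Shearer's criterion and to more general parallel settings, and matched the randomized bounds for several specific problems. To our knowledge, all general deterministic polynomial-time algorithms for unbounded $d$ have needed this \emph{exponential slack}.

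The reason is that these algorithms list the witness trees of the resampling process, up to the size at which a union bound over the whole instance applies. When $epd=1/2$, this size is about $\log m$, and there are $m^{\Theta(\log d)}$ such trees. For $k$-SAT with $2^k/\poly(k)$ occurrences, the resulting time bound is $m^{O(k/\log k)}$. Harvey, Srivastava \& Vondr\'ak \cite{hsv} gave a different approach, which rounds the variables under the guidance of the independence polynomial, but its running time is only sub-exponential.

\textbf{Concentration bounds for polynomials.} A similar obstacle arises for polynomials of independent variables. The tail bounds of Kim \& Vu \cite{kim-vu} and Schudy \& Sviridenko \cite{ss} rest on high moments. The direct way to compute such a moment runs through all logarithmically long tuples of monomials. Harris \cite{harris-mis} got around this for the polynomials that arise in hypergraph maximal independent set, by tracking derivatives of every order. He asked for a derandomization of polynomial concentration that is general and clean.

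The two subjects meet in the partial resampling algorithm of Harris \& Srinivasan \cite{hs}. It keeps many polynomials below given thresholds, under a local condition that involves only their first derivatives. That algorithm is randomized.

\subsection{Our contributions}
Our first result replaces exponential slack by a polynomial in the arity. Here $N$ denotes the input size; the computational model is in Section~\ref{notation-sec}.

\begin{theorem}
\label{lll-thm}
There is an absolute constant $c_1>0$ with the following property. Suppose that each bad event depends on at most $k$ variables, and that every variable $v$ satisfies
$$
\sum_{B:\, v \in \var(B)} \Pr(B) \leq c_1/k^2 .
$$
Then a deterministic algorithm finds an assignment avoiding all bad events in $\poly(N)$ time.
\end{theorem}

In particular, we can solve $k$-SAT with $c_1 2^k/k^2$ occurrences per variable, and two-color $k$-uniform hypergraphs of maximum degree $c_1 2^{k-1}/k^2$. The exponent of the running time is an absolute constant. For $k$-SAT, the number of occurrences is within a factor $O(k)$ of the NP-hardness threshold; the previous gap was $2^{\delta k}$.

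Theorem~\ref{lll-thm} follows from a statement about polynomials. Call a polynomial in the indicators $[X_v=i]$ \emph{positive} if its coefficients are non-negative and no monomial uses a variable $X_v$ twice. Let $S^{(v)}$ be the sum of the monomials of $S$ that involve $X_v$.

\begin{theorem}
\label{poly-thm}
There is an absolute constant $c>0$ with the following property. Let $S_1,\dots,S_m$ be positive polynomials of degree at most $k$, let $\lambda_1,\dots,\lambda_m>0$, and let $0<\epsilon \leq 1$. Suppose that every variable $v$ satisfies
$$
\sum_{j=1}^m \frac{\bE[S_j^{(v)}(X)]}{\lambda_j} \leq \frac{c\,\epsilon^2}{k^2}.
$$
Then a deterministic algorithm finds, in $\poly(N,1/\epsilon)$ time, an assignment $x$ with
$$
S_j(x) \leq (1+\epsilon)\bE[S_j(X)]+\lambda_j \qquad \text{for all $j$.}
$$
\end{theorem}

For example, if $\sum_j \bE[S_j^{(v)}] \leq t$ for every $v$, then the additive error is $O(k^2t/\epsilon^2)$. There are no logarithmic factors, no conditions on higher derivatives, and no exponential dependence on the degree. The existence of $x$ follows from \cite{hs}, which needs only order $\epsilon/k$ on the right-hand side; our contribution is to find it deterministically. Since our algorithm is sequential and our hypothesis sums over all the polynomials, the result is incomparable to the parallel derandomization in \cite{harris-mis}.

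The algorithm, given in Section~\ref{round-sec}, does no resampling. It gives each Boolean variable two weights, one for each value, whose sum exceeds one. The excess determines a \emph{capacity}, which must stay above the \emph{load} that the polynomials place on the variable. With $r$ undecided variables, we thus have $r$ constraints and $2r$ degrees of freedom. We design the capacity so that, at any stationary point of a barrier function, the Hessian of the constraints has at least $r+1$ negative directions. One of these preserves all $r$ constraints to first order, so the descent can always continue.

Counting constraints against undecided variables goes back to Beck \& Fiala \cite{bf}. Our barrier and its second-order analysis are in the spirit of \cite{bss,blv,pv}, and the descent step is standard in non-convex optimization \cite{np}. The form of the load is taken from \cite{hs}. The new ingredients are the capacity function and the trace inequality that it satisfies.

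In Section~\ref{sharp-sec}, we combine Theorem~\ref{lll-thm} with witness trees whose size does not depend on $m$ or $n$. This reaches the usual LLL criterion.

\begin{theorem}
\label{sharp-thm}
Fix $\epsilon \in (0,1)$. If $epd \leq 1-\epsilon$, then a deterministic algorithm finds an assignment avoiding all bad events in time
$$
\poly(N) \cdot (2d)^{O(\min\{k\log (2k),\ \log (2dk)\})},
$$
where only the constant in the $O(\cdot)$ depends on $\epsilon$.
\end{theorem}

This is polynomial when $k$ is bounded, and also when $dk \leq 2^{O(\sqrt{\log N})}$. For $k$-SAT it is $\poly(N)\,2^{O(k^2)}$, in place of $N^{O(k)}$. We do not obtain polynomial time under this criterion for all $k$ and $d$; see Section~\ref{conclude-sec}.

\subsection{Notation}
\label{notation-sec}
Variable $X_v$ takes values in a finite set $D_v$, with rational probabilities $p_{vi}$. A \emph{literal} is a pair $(v,i)$ with $i \in D_v$. We write a positive polynomial as
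$$
S(y)=\sum_Z a_Z \prod_{(v,i)\in Z} y_{vi}, \qquad a_Z \geq 0,
$$
where each $Z$ contains at most one literal of each variable. For an assignment $x$, we let $S(x)$ be the value at $y_{vi}=[x_v=i]$, where $[\cdot]$ is the indicator. Thus $\bE[S(X)]$ is the value at $y_{vi}=p_{vi}$. We set $S^{(v,i)}=y_{vi}\,\partial S/\partial y_{vi}$, so that $S^{(v)}=\sum_i S^{(v,i)}$.

A bad event $B$ has a non-empty variable set $\var(B)$. Its \emph{indicator polynomial} $S_B$ has one monomial $\prod_{v \in \var(B)} y_{v x_v}$ for each assignment $x$ to $\var(B)$ on which $B$ holds.

We let $N$ bound $n$, $m$, the domain sizes and the bit-lengths of all numerical inputs. We assume that each input polynomial can be evaluated at any non-negative rational point, in time polynomial in $N$ and the bit-length of the point. This holds if the monomials are listed. For a bad event, it amounts to computing its probability under a given product distribution. This is possible for clauses, lists of forbidden tuples, decision trees and read-once branching programs.

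Logarithms are natural unless a base is shown. For symmetric matrices, $M \succeq M'$ means that $M-M'$ is positive semidefinite.

\section{The rounding algorithm}
\label{round-sec}
In this section all variables are Boolean. We write $y_v=(y_{v0},y_{v1})$, and prove the following weighted form of our result.

\begin{theorem}
\label{core-thm}
Let $S_1,\dots,S_m$ be positive polynomials and $t_1,\dots,t_m$ be thresholds. Suppose we are given a non-negative rational point $y$ such that $S_j(y)<t_j$ for all $j$, and such that every $v$ satisfies
\begin{equation}
\label{criterion}
\mu_v:=y_{v0}+y_{v1}-1>0, \qquad \sum_{j=1}^m \frac{S_j^{(v)}(y)}{t_j-S_j(y)} \leq 2^{-12}\mu_v^2 .
\end{equation}
Let $\mu=\min\{1,\mu_1,\dots,\mu_n\}$. Then a deterministic algorithm finds, in $\poly(N,1/\mu)$ time, an assignment $x$ with $S_j(x)<t_j$ for all $j$.
\end{theorem}

With $\mu_v$ in place of $2^{-12}\mu_v^2$, condition (\ref{criterion}) is the criterion for the randomized algorithm of \cite{hs}. We may assume $k \leq n$ throughout, and we fix
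$$
P=2^{12}n/\mu^2, \qquad \gamma=1/(4P).
$$

\subsection{Measuring the slack}
\begin{definition}[Load]
At a point where $S_j(y)<t_j$ for all $j$, we set $R_j(y)=1/(t_j-S_j(y))$. The \emph{load} on $v$ is
$$
g_v(y)=\sum_j S_j^{(v)}(y)R_j(y).
$$
\end{definition}

Decreasing a coordinate of $y$ cannot increase any $S_j$, $R_j$ or $g_v$.

\begin{definition}[Capacity]
For $a,b>0$ we set
$$
\rho(a,b)=\frac{a+b-1}{\sqrt{ab}}, \qquad w(a,b)=2^{-11}\rho^2e^{2\rho}.
$$
The \emph{capacity} of $v$ is $w(y_v)$.
\end{definition}

Undecided variables will lie in the triangle $\Omega=\{(a,b): a<1,\ b<1,\ a+b>1\}$. There $0<a+b-1<\min(a,b)$, and so
\begin{equation}
\label{w-bounds}
a+b-1 \leq \rho<1, \qquad 2^{-11}\rho^2 \leq w \leq 2^{-8}\rho^2 \qquad \text{on $\Omega$.}
\end{equation}

The algorithm maintains $y$ and a set $A$ of \emph{alive} variables. Its potential is
$$
\Phi(y)=\sum_{v\in A}\frac{1}{\sigma_v(y)}, \qquad \text{where } \sigma_v(y)=w(y_v)-g_v(y).
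$$

\begin{definition}[Valid state]
The state $(A,y)$ is \emph{valid} if:
\begin{enumerate}
\item[(V1)] $y_v \in \{(1,0),(0,1)\}$ for $v \notin A$, and $y_v \in \Omega$ for $v \in A$;
\item[(V2)] $S_j(y)<t_j$ for all $j$;
\item[(V3)] $\sigma_v(y)>0$ for all $v \in A$, and $\Phi(y) \leq P$.
\end{enumerate}
\end{definition}

In a valid state, each $v \in A$ has $w(y_v) \geq \sigma_v \geq 1/P$. By (\ref{w-bounds}), this gives
\begin{equation}
\label{rho-lower}
\rho(y_v)^2 \geq 256/P .
\end{equation}

We move $y$ multiplicatively. For $z \in \mathbb R^{A\times\{0,1\}}$, let $y\circ e^z$ be the point obtained by multiplying each alive coordinate $y_{vi}$ by $e^{z_{vi}}$. \emph{All derivatives in the rest of this section are taken with respect to these logarithmic coordinates $z$.} In particular $\partial_{vi}S=S^{(v,i)}$.

\subsection{Algorithm overview}
If a weight $y_{vi}$ reaches one, then we can \emph{freeze} $v$: we set $y_{vi}=1$ and $y_{v,1-i}=0$, and remove $v$ from $A$. This only decreases coordinates, so it harms no other variable. The rest of the time, the algorithm takes small steps that decrease $\Phi$. The analysis rests on two facts.

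\begin{proposition}
\label{curve-prop}
In a valid state with $A \neq \emptyset$, either $\|\nabla\Phi\|_\infty \geq \gamma$, or $\nabla^2\Phi$ has an eigenvalue at most $-\gamma$.
\end{proposition}

\begin{proposition}
\label{smooth-prop}
There is an absolute constant $C$ such that the following holds for $H=P^C$ and every valid state. At each point $y\circ e^z$ with $\|z\|_2 \leq 1/H$, condition (V2) holds, each $v\in A$ has $\rho>0$ and $\sigma_v>0$, and the derivatives of $\Phi$ of orders $1$, $2$ and $3$ along any unit vector have magnitude at most $H$.
\end{proposition}

Proposition~\ref{curve-prop} is the heart of the paper. We prove it in Section~\ref{curve-sec}, after analyzing the capacity in Section~\ref{capacity-sec}. Proposition~\ref{smooth-prop} is routine, and is proved in Appendix~\ref{smooth-app}. The algorithm uses the step length $\tau=\gamma/(2H)$.

\begin{algorithm}[H]
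\begin{algorithmic}[1]
\State Set $A=\{1,\dots,n\}$, and freeze each variable that has a weight at least $1$.
\While{$A \neq \emptyset$}
\State Find a unit vector $\theta$ such that $\theta^T (\nabla^2\Phi)\, \theta$ is within $\gamma/2$ of the least eigenvalue of $\nabla^2\Phi$.
\State Let $\mathcal Z$ consist of $\theta$, the $2|A|$ coordinate vectors, and their negatives.
\State Choose $z\in\mathcal Z$ to minimize $\Phi(y\circ e^{\tau z})$, and update $y \leftarrow y\circ e^{\tau z}$.
\State Freeze each alive variable that has a weight at least $1$.
\EndWhile
\State Output the assignment given by $x_v=y_{v1}$.
\end{algorithmic}
\caption{ROUND($y$)}
\end{algorithm}

\subsection{The capacity function}
\label{capacity-sec}
\begin{proposition}
\label{local-prop}
Fix $(a,b)\in\Omega$. Let $(w_0,w_1)$ be the gradient and $W$ the Hessian of $w$ with respect to $(\log a,\log b)$. Then $W \succeq 2^{-15}\rho^3 I$. Furthermore, if a symmetric $2\times2$ matrix $M$ satisfies
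\begin{equation}
\label{M-cond}
0 \leq M_{ii'} \leq [i=i']\,w_i+w\,(w_i+w_{i'}) \qquad \text{for $i,i'\in\{0,1\}$},
\end{equation}
then $\tr(W^{-1}M) \leq 1-\rho^2/64$.
\end{proposition}
\begin{proof}
Define
$$
\alpha=\frac{a+b}{\sqrt{ab}}, \qquad \beta=\frac{a-b}{\sqrt{ab}}, \qquad \zeta=\frac{1}{\sqrt{ab}}.
$$
Then $\rho=\alpha-\zeta$ and $\alpha^2-\beta^2=4$. On $\Omega$ we also have $\zeta>1$, $|\beta|<\zeta$ and $\alpha<2\zeta$.

Differentiating $\rho=\sqrt{a/b}+\sqrt{b/a}-1/\sqrt{ab}$ shows that its gradient has the positive entries
$$
r_0=(\zeta+\beta)/2, \qquad r_1=(\zeta-\beta)/2.
$$
Its Hessian has diagonal entries $\rho/4$ and off-diagonal entries $-(\alpha+\zeta)/4$.

Write $w=\phi(\rho)$ and $\kappa=\phi''(\rho)/\phi'(\rho)$. Since $\phi'(\rho)=2^{-10}\rho(1+\rho)e^{2\rho}$, we have
\begin{equation}
\label{kappa-eq}
\kappa\rho=1+2\rho+\frac{\rho}{1+\rho}, \qquad \text{and hence} \qquad 1+\tfrac52\rho \leq \kappa\rho \leq \tfrac72 .
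\end{equation}
By the chain rule, $w_i=\phi' r_i$ and $W=\phi' K$, where
$$
K=\begin{pmatrix} \rho/4+\kappa r_0^2 & \kappa r_0r_1-(\alpha+\zeta)/4 \\ \kappa r_0r_1-(\alpha+\zeta)/4 & \rho/4+\kappa r_1^2 \end{pmatrix}.
$$
Let $J=K_{11}r_0+K_{00}r_1$, which is positive. Using $r_0+r_1=\zeta$, $r_0r_1=(\zeta^2-\beta^2)/4$ and $r_0^2+r_1^2=(\zeta^2+\beta^2)/2$, we compute
$$
\det K=\frac{\zeta}{4}\bigl(\kappa(\alpha\zeta-\beta^2)-\alpha\bigr), \qquad J=\frac{\zeta}{4}\bigl(\rho+\kappa(\zeta^2-\beta^2)\bigr).
$$
Subtracting, and using (\ref{kappa-eq}) and $\zeta>1$, gives
\begin{equation}
\label{gap-eq}
\det K-J=\frac{\zeta^2}{4}\Bigl(\kappa\rho-1-\frac{2\rho}{\zeta}\Bigr) \geq \frac{\zeta^2\rho}{8}.
\end{equation}
Thus $K$ has positive diagonal and positive determinant, so it is positive definite. Since $\alpha\zeta-\beta^2=4-\alpha\rho \leq 4$, we also have
\begin{equation}
\label{upper-eq}
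J<\det K \leq \kappa\zeta \leq \frac{7\zeta}{2\rho}, \qquad \tr K \leq \frac{\rho}{2}+\kappa\zeta^2 \leq \frac{4\zeta^2}{\rho}.
\end{equation}
The least eigenvalue of $K$ is at least $\det K/\tr K \geq \rho^2/32$. As $\phi' \geq 2^{-10}\rho$, this proves the first claim.

For the second claim, note that $-K_{01} \leq (\alpha+\zeta)/4 \leq 3\zeta/4$ and $0 \leq M_{01} \leq w\phi'\zeta$. Therefore
$$
\tr(W^{-1}M)=\frac{K_{11}M_{00}+K_{00}M_{11}-2K_{01}M_{01}}{\phi'\det K} \leq \frac{(1+2w)J+\frac32 w\zeta^2}{\det K}.
$$
By (\ref{upper-eq}) and $w \leq \rho^2/256$,
$$
2wJ+\tfrac32 w\zeta^2 \leq 9w\zeta^2/\rho \leq \zeta^2\rho/16.
$$
This is at most half of the gap in (\ref{gap-eq}). Consequently
\[
\tr(W^{-1}M) \leq 1-\frac{\zeta^2\rho}{16\det K} \leq 1-\frac{\zeta\rho^2}{56} \leq 1-\frac{\rho^2}{64}. \qedhere
\]
\end{proof}

\noindent\textbf{Remark on the form of the capacity.} The identity in (\ref{gap-eq}) holds for any increasing function $\phi$. It shows that we need $\rho\phi''/\phi'>1$, so $\phi$ must vanish at least quadratically at $\rho=0$. This is the source of the square in (\ref{criterion}).

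\subsection{Negative curvature: proof of Proposition~\ref{curve-prop}}
\label{curve-sec}
Fix a valid state and let $r=|A| \geq 1$. Suppose that $\|\nabla\Phi\|_\infty<\gamma$. For $v \in A$, let $\xi_v$ be the current value of $\sigma_v^{-2}$. Treating the $\xi_v$ as constants, define
$$
G=\sum_{v\in A}\xi_v g_v, \qquad Q=\nabla^2G.
$$
Let $\Lambda$ be the $2r\times2r$ block-diagonal matrix whose block at $v$ is $\Lambda_v=\xi_v\nabla^2w(y_v)$. Differentiating $\Phi$ gives
\begin{align}
\partial_{ui}\Phi&=\partial_{ui}G-\xi_u w_i(y_u), \label{grad-eq}\\
\nabla^2\Phi&=Q-\Lambda+\sum_{v\in A}2\sigma_v^{-3}\,(\nabla\sigma_v)(\nabla\sigma_v)^T. \label{hess-eq}
\end{align}
By (\ref{w-bounds}) we have $\xi_v \geq w(y_v)^{-2} \geq 2^{16}\rho(y_v)^{-4}$. So Proposition~\ref{local-prop} shows that $\Lambda \succeq I$.

We need only two properties of $Q$: it is positive semidefinite, and its diagonal blocks are controlled by the gradient of $G$.

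\begin{proposition}
\label{Q-prop}
We have $Q \succeq 0$. Furthermore, for $u\in A$ and $i,i'\in\{0,1\}$,
$$
0 \leq \partial_{ui}\partial_{ui'}G \leq [i=i']\,\partial_{ui}G+w(y_u)\bigl(\partial_{ui}G+\partial_{ui'}G\bigr).
$$
\end{proposition}
\begin{proof}
Since $G$ is a non-negative combination of functions $F=S_j^{(v)}R_j$, it suffices to prove both claims for one such $F$. Where $S_j<t_j$, we have the convergent expansion
$$
F=\sum_{s\geq0}t_j^{-s-1}S_j^{(v)}S_j^{\,s}.
$$
In logarithmic coordinates, this is a non-negative combination of exponentials of linear functions. Hence $F$ is convex.

Next, write $T=S_j^{(v)}$, $R=R_j$ and $s_i=S_j^{(u,i)}$, and abbreviate $\partial_{ui}$ as $\partial_i$. No monomial of a positive polynomial uses $u$ twice. Therefore $\partial_i\partial_{i'}T=[i=i']\,\partial_iT$ and $\partial_{i'}s_i=[i=i']\,s_i$. Also $\partial_iR=s_iR^2$. It follows that
\begin{align*}
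\partial_iF&=R\,\partial_iT+Ts_iR^2 \;\geq\; 0,\\
\partial_i\partial_{i'}F&=[i=i']\,\partial_iF+Rs_i\,\partial_{i'}F+Rs_{i'}\,\partial_iF .
\end{align*}
Finally, $0 \leq Rs_i \leq g_u(y)<w(y_u)$ by (V3).
\end{proof}

Let $Q_u$ be the $2\times2$ diagonal block of $Q$ at $u$. By (\ref{grad-eq}), we have $\partial_{ui}G \leq \xi_uw_i(y_u)+\gamma$. Combining this with Proposition~\ref{Q-prop}, we can write $Q_u=\xi_uM+M'$, where $M$ satisfies (\ref{M-cond}) at the point $y_u$ and the entries of $M'$ lie in $[0,2\gamma]$. The entries of $\Lambda_u^{-1}$ have magnitude at most one. So Proposition~\ref{local-prop} and (\ref{rho-lower}) give
$$
\tr(\Lambda_u^{-1}Q_u) \leq 1-\frac{\rho(y_u)^2}{64}+8\gamma \leq 1-\frac4P+\frac2P=1-\frac2P .
$$
As $\Lambda$ is block-diagonal, summing over $u$ yields
$$
\tr\bigl(\Lambda^{-1/2}Q\Lambda^{-1/2}\bigr) \leq (1-2/P)\,r .
$$

The matrix $\Lambda^{-1/2}Q\Lambda^{-1/2}$ is positive semidefinite and has $2r$ eigenvalues. Its $r^{\text{th}}$ largest eigenvalue is therefore at most $1-2/P$, and so at least $r+1$ of its eigenvalues are at most $1-2/P$. Hence there is a subspace of dimension $r+1$ on which
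$$
\theta^TQ\theta \leq (1-2/P)\,\theta^T\Lambda\theta.
$$
This subspace contains a unit vector $\theta$ orthogonal to all $r$ vectors $\nabla\sigma_v$. For this vector, the last sum in (\ref{hess-eq}) contributes nothing, and
$$
\theta^T(\nabla^2\Phi)\,\theta \leq -\frac2P\,\theta^T\Lambda\theta \leq -\frac2P \leq -\gamma .
$$
This proves Proposition~\ref{curve-prop}. \qed

\subsection{Producing the assignment}
\begin{proof}[Proof of Theorem~\ref{core-thm}]
After line 1 of ROUND, every alive variable has $y_v\in\Omega$. By (\ref{w-bounds}), its capacity is at least $2^{-11}\mu_v^2$. By (\ref{criterion}), its load is at most $2^{-12}\mu_v^2$. Thus $\Phi \leq P$, and the state is valid.

Now consider an iteration that starts in a valid state. Since $\tau \leq 1/(8H)$, Proposition~\ref{smooth-prop} applies to every candidate step. There are two cases, by Proposition~\ref{curve-prop}.

If $\|\nabla\Phi\|_\infty \geq \gamma$, then by Taylor's theorem some coordinate step changes $\Phi$ by at most
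$$
-\gamma\tau+H\tau^2/2=-\tfrac34\gamma\tau.
$$
Otherwise, the vector found in line 3 satisfies $\theta^T(\nabla^2\Phi)\theta \leq -\gamma/2$. One of $\theta$ and $-\theta$ has non-positive inner product with $\nabla\Phi$. The step in that direction changes $\Phi$ by at most
$$
-\gamma\tau^2/4+H\tau^3/6=-\gamma\tau^2/6.
$$
In both cases, line 5 decreases $\Phi$ by at least $\delta:=\gamma\tau^2/6=P^{-O(1)}$.

After this step, (V2) holds and every alive variable has $\rho>0$ and $\sigma_v>0$. Freezing removes terms from $\Phi$ and does not increase the other terms. Each variable that stays alive has both weights below one and has $\rho>0$, so it lies in $\Omega$. Thus the new state is valid.

Since $0 \leq \Phi \leq P$, there are at most $P/\delta$ iterations. At the end $y$ is the indicator vector of $x$, and (V2) gives $S_j(x)<t_j$. Appendix~\ref{smooth-app} shows that each iteration can be carried out in polynomial time with finite precision, at the cost of replacing $\delta$ by $\delta/2$.
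\end{proof}

\section{General domains}
\label{domain-sec}
To apply Theorem~\ref{core-thm}, we encode each variable by a binary tree of Boolean choices. A balanced tree would lose a factor depending on the domain size. We avoid this by shaping the tree according to the loads, so that deep nodes need very little excess weight.

\begin{proof}[Proof of Theorem~\ref{poly-thm}]
We take $c=2^{-21}$ and let $L=c\epsilon^2/k^2$. We may discard values of probability zero, and then substitute for any variable that has only one value.

Fix a variable $v$. For $i \in D_v$, define
$$
L_i=\sum_j\frac{\bE[S_j^{(v,i)}(X)]}{\lambda_j}, \qquad \omega_i=\frac12\Bigl(\frac{L_i}{L}+\frac{1}{|D_v|}\Bigr), \qquad \ell_i=\lceil\log_2(1/\omega_i)\rceil .
$$
By hypothesis $\sum_i\omega_i \leq 1$, so $\sum_i2^{-\ell_i} \leq 1$. By Kraft's inequality, we can build a binary tree with leaf set $D_v$ in which leaf $i$ has depth $\ell_i \leq \log_2|D_v|+2$. Note that $L_i \leq 2L\omega_i \leq 4L\,2^{-\ell_i}$. So each node $u$ at depth $\ell$ satisfies
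\begin{equation}
\label{node-load}
\sum_{i \text{ below } u}L_i \leq 4L\,2^{-\ell}.
\end{equation}

Give each node with two children an independent Boolean variable. It selects a child with probability proportional to the total probability of the leaves below that child. Following these selections from the root yields a value with the distribution of $X_v$.

Do this for every $v$, and replace each $y_{vi}$ by the product of the Boolean literals on the path to leaf $i$. This turns $S_j$ into a positive polynomial $\tilde S_j$ in the Boolean variables. On every Boolean assignment, $\tilde S_j$ equals the value of $S_j$ on the decoded assignment. The monomials of $\tilde S_j$ that involve a node $u$ come from the monomials of $S_j$ that use a leaf below $u$.

For a Boolean variable $u$ at depth $\ell$, set
$$
\mu_u=\frac{\epsilon}{8k}\Bigl(\frac34\Bigr)^{\ell},
$$
and let $y_u$ be $1+\mu_u$ times its probability vector. Along any path from a root, the $\mu_u$ sum to at most $\epsilon/(2k)$. Hence the value of each monomial at $y$ is at most $e^{\epsilon/2} \leq 1+\epsilon$ times its expectation.

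Set $t_j=(1+\epsilon)\bE[S_j(X)]+\lambda_j$, so that $t_j-\tilde S_j(y) \geq \lambda_j$. By (\ref{node-load}),
$$
\sum_j\frac{\tilde S_j^{(u)}(y)}{t_j-\tilde S_j(y)} \leq 8L\,2^{-\ell}=2^{-18}\,\frac{\epsilon^2}{k^2}\,2^{-\ell} \leq 2^{-12}\mu_u^2,
$$
where the last step uses $(3/4)^2 \geq 1/2$. Also $1/\mu_u \leq \poly(N,1/\epsilon)$, since the trees have logarithmic depth. So Theorem~\ref{core-thm} applies, and we decode its output.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lll-thm}]
Take $c_1=c/2$. Apply Theorem~\ref{poly-thm} to the indicator polynomials $S_B$, with $\epsilon=1$ and every $\lambda_B=1/2$. These have degree at most $k$. Also $\bE[S_B^{(v)}]$ equals $\Pr(B)$ if $v\in\var(B)$, and equals zero otherwise. So the hypothesis holds. The output satisfies $S_B(x) \leq 2\Pr(B)+1/2<1$ for each $B$, and hence avoids $B$.
\end{proof}

\section{The criterion $epd \leq 1-\epsilon$}
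\label{sharp-sec}
We now prove Theorem~\ref{sharp-thm}, using the resampling table and witness trees of Moser \& Tardos \cite{mt}. Earlier derandomizations choose the table by a union bound over all large witness trees. We treat these trees as the bad events of a new instance, and choose the table by Theorem~\ref{lll-thm}. This lets us use much smaller trees. The idea of leaving the root of a tree unchecked comes from the partial witness trees of \cite{cgh}.

\subsection{Witness trees}
The \emph{table} has independent entries $Y(v,0),Y(v,1),\dots$ for each variable $v$, each distributed as $X_v$. The resampling process starts with $X_v=Y(v,0)$. While some bad event holds, it selects the first such event and advances each of its variables to the next entry. Let $B_t$ be the event selected at step $t$.

A step $s<t$ is a \emph{predecessor} of $t$ if $B_s$ and $B_t$ share a variable. Let $U_t$ be the smallest set of steps that contains $t$ and all predecessors of its members.

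A \emph{witness tree} is a rooted tree whose nodes are labelled by bad events. The label of each child shares a variable with that of its parent, and labels on the same level share no variable. For a node $u$ and a variable $v$ of its label, let $n_u(v)$ be the number of deeper nodes whose labels involve $v$. We say that $u$ \emph{passes} if its label holds on the entries $Y(v,n_u(v))$. Different nodes read disjoint sets of entries, so they pass independently, each with probability at most $p$.

\begin{proposition}
\label{tree-prop}
Let $U$ be a union of sets $U_s$, where each $s$ is a predecessor of $t$. Then there is a witness tree with $|U|+1$ nodes in which every non-root node passes. If $U=U_t\setminus\{t\}$, then the root passes as well.
\end{proposition}
\begin{proof}
Start with a root labelled $B_t$, and scan $U$ in decreasing order. Attach step $s$, labelled $B_s$, as a child of a deepest existing node whose label shares a variable with $B_s$. Such a node exists, since $s$ is a predecessor of a later member of $U\cup\{t\}$.

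Of two nodes whose labels share a variable, the earlier one is strictly deeper. So we get a witness tree, and $n_s(v)$ counts the earlier steps in $U$ that involve $v$. If $U$ contains all predecessors of $s$, then this is the position of $v$ in the table just before step $s$, and so node $s$ passes. This applies to every $s\in U$, and also to $t$ when $U=U_t\setminus\{t\}$.
\end{proof}

Let $\vartheta=1-\epsilon/2$ and $\eta=\vartheta/(ed)$. Since $1-\epsilon \leq \vartheta^2$, we have $p \leq \eta e^{-\epsilon/2}$. Give a witness tree with $s$ nodes the weight $\eta^s$.

\begin{proposition}
\label{weight-prop}
The witness trees with a given root label have total weight at most $1$. For each variable $v$, the witness trees with some label involving $v$ have total weight at most $2/\epsilon$.
\end{proposition}
\begin{proof}
The children of a node have distinct labels, drawn from at most $d$ events. We have
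$$
\eta(1+\vartheta/d)^d \leq \vartheta e^{\vartheta-1}/d \leq \vartheta/d.
$$
By induction on the height, the trees with a given root label thus have total weight at most $\vartheta/d$.

For the second claim, mark a node whose label involves $v$, and suppose that it has depth $\ell$. There are at most $d$ choices for its label, and then at most $d$ for each successive ancestor. Each of these $\ell+1$ nodes, together with the subtrees attached to it off this path, contributes a factor of at most $\eta(1+\vartheta/d)^d \leq \vartheta/d$. The total is at most $\sum_{\ell\geq0}\vartheta^{\ell+1} \leq 2/\epsilon$.
\end{proof}

\subsection{Choosing the table}
\begin{proof}[Proof of Theorem~\ref{sharp-thm}]
For an integer $L \geq 2$, we define two instances whose variables are the first $2kL$ table entries of each $X_v$. Either one suffices, and we use the one that gives the better time bound.

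\emph{Instance (a).} For each witness tree with between $L$ and $kL$ nodes, there is a bad event stating that all its nodes pass. Each such event depends on at most $k^2L$ entries. By Proposition~\ref{weight-prop}, the events that read a given entry have total probability at most $(2/\epsilon)e^{-\epsilon L/2}$. This is at most $c_1/(k^2L)^2$ for some $L=O(\log(2k))$.

\emph{Instance (b).} For each witness tree with between $L$ and $2L$ nodes, there is a bad event stating that all its non-root nodes pass. Each such event depends on at most $2kL$ entries. The events that read a given entry have total probability at most $(2/\epsilon)\eta^{-1}e^{-\epsilon(L-1)/2}$. This is at most $c_1/(2kL)^2$ for some $L=O(\log(2dk))$.

By Proposition~\ref{weight-prop}, there are at most $m\eta^{-s} \leq m(2ed)^s$ witness trees with at most $s$ nodes. They can be listed by adding one leaf at a time. The indicator polynomial of each new event is a product of original indicator polynomials on disjoint sets of entries, so it can be evaluated efficiently. Thus Theorem~\ref{lll-thm} finds, within the stated time, a table that avoids all bad events of the chosen instance.

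Run the resampling process on this table. Suppose that some step has $|U_t| \geq L$, and take the first such $t$. For each variable of $B_t$, consider the last earlier step $s$ that involves it, if there is one. Then $U_t\setminus\{t\}$ is the union of these sets $U_s$. There are at most $k$ of them, and each has size at most $L-1$.

In case (a), we get $L \leq |U_t| \leq kL$, and Proposition~\ref{tree-prop} gives a bad event that holds on the table. In case (b), add the sets $U_s$ one at a time until their union has at least $L-1$ elements. It then has fewer than $2L$ elements, and again Proposition~\ref{tree-prop} gives a bad event that holds. Both cases contradict our choice of table.

So every step has $|U_t|<L$. All steps up to $t$ that involve a given variable of $B_t$ lie in $U_t$, so each variable is advanced fewer than $L$ times. The process therefore stops within $nL$ steps, at an assignment that avoids all the original bad events.
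\end{proof}

\section{Conclusion}
\label{conclude-sec}
The method of conditional expectations requires the expectations of all the polynomials to have a small sum. We have shown that, in deterministic polynomial time, it is enough for this sum to be small at each variable. For the LLL, this removes the exponential slack for events of small arity. Several questions remain.

For $k$-SAT, a factor of order $k$ separates Theorem~\ref{lll-thm} from the existential bound. It comes from the quadratic capacity. Our dimension count uses nothing about the vectors $\nabla\sigma_v$ except their number, and a better bound would seem to need their structure. Theorem~\ref{sharp-thm} closes the gap, up to a constant factor, in polynomial time only for $k=O(\sqrt{\log N})$.

Theorem~\ref{lll-thm} is also weak for events that depend on very many variables. Theorem~\ref{poly-thm} helps if such an event is bounded above by a positive polynomial of low degree, but this need not be the case. A deterministic polynomial-time algorithm under the sole condition that $pd$ is below a small constant remains open.

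Finally, our algorithm is sequential, and it controls only upper deviations. It would be interesting to have an NC version, as is available under exponential slack \cite{cgh,harris-lll}.

\appendix

\section{Smoothness and precision}
\label{smooth-app}
\begin{proof}[Proof of Proposition~\ref{smooth-prop}]
Fix a valid state, and let $V_j=\sum_{v\in A}S_j^{(v)}(y)$. This bounds the total value of the monomials of $S_j$ that involve an alive variable. Also
$$
R_j(y)V_j \leq \sum_{v\in A}g_v(y) \leq n.
$$

Let $\|z\|_2 \leq 1/(4n^2)$ and $y'=y\circ e^z$. Each monomial has at most $n$ literals, so its value changes by a factor within $1\pm1/(2n)$. Hence
$$
|S_j(y')-S_j(y)| \leq \frac{V_j}{2n} \leq \frac{1}{2R_j(y)}.
$$
So (V2) holds at $y'$, and $R_j(y') \leq 2R_j(y)$.

Consider derivatives at $y'$ along a unit vector. For $1 \leq s \leq 3$, the $s^{\text{th}}$ derivative of $S_j$ has magnitude at most $2n^sV_j$. For $0 \leq s \leq 3$, that of $S_j^{(v)}$ has magnitude at most $2n^sS_j^{(v)}(y)$. Each derivative of $R_j$ of order at most three is a sum of $O(1)$ terms, each of the form $R_j^{1+h}$ times a product of $h \leq 3$ derivatives of $S_j$. Since $R_j(y)V_j \leq n$, it has magnitude at most $O(n^6)R_j(y)$. By the product rule, the derivatives of $g_v$ up to order three have magnitude at most $O(n^6)g_v(y)=O(n^6)$.

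Next consider the capacity at $y_v=(a,b)\in\Omega$. We have
$$
\frac{\rho}{\sqrt{ab}}=\frac{a+b-1}{ab}<\frac{1}{\max(a,b)}<2.
$$
By (\ref{rho-lower}), this gives $1/\sqrt{ab} \leq \sqrt P$; in particular $a,b \geq 1/P$. In logarithmic coordinates, $\rho$ is a signed sum of three exponentials, each at most $1/\sqrt{ab}$ at $y$. So its derivatives up to order three are $O(\sqrt P)$ throughout the ball. On a smaller ball of radius $P^{-O(1)}$, we therefore have $0<\rho<2$, and the derivatives of $w$ up to order three are $P^{O(1)}$.

Since $n \leq P$, the derivatives of each $\sigma_v$ up to order three are $P^{O(1)}$. As $\sigma_v(y) \geq 1/P$, we have $\sigma_v \geq 1/(2P)$ on a ball of radius $P^{-O(1)}$. On this ball, the derivatives of $\Phi=\sum_v1/\sigma_v$ up to order three are $P^{O(1)}$.
\end{proof}

It remains to implement an iteration of ROUND. Each $S_j$ is affine in each coordinate of $y$. So its partial derivatives up to order three are obtained from $O(1)$ evaluations, in which some coordinates are set to zero. These determine $g_v$, its gradient and its Hessian exactly at any rational point. The capacity and its derivatives are elementary functions. Hence $\Phi$ and $\nabla^2\Phi$ can be computed to within any error $P^{-O(1)}$ in polynomial time. Line 3 is then a standard approximate eigenvector computation, on a symmetric matrix of norm at most $H$.

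To bound bit-lengths, we round the alive coordinates of each candidate point to a rational grid of spacing at most $P^{-C'}$, for a large constant $C'$. These coordinates are at least $1/(2P)$, so the rounding moves $z$ by $O(P^{2-C'})$. The rounded point stays in the ball of Proposition~\ref{smooth-prop}, where $\Phi$ is $H$-Lipschitz. For $C'$ large enough, the rounding and the numerical errors together cost at most $\delta/2$ per iteration. The test for freezing is an exact comparison of rational numbers.

\end{document}
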